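\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\scrB{{\mathcal B}}
\def\scrH{{\mathcal H}}
\def\scrK{{\mathcal K}}
\def\scrL{{\mathcal L}}
\def\scrM{{\mathcal M}}
\def\scrN{{\mathcal N}}
\def\scrO{{\mathcal O}}
\def\Sph{{\mathrm S_1^{d-1}}}
\def\SL{\operatorname{SL}}
\def\SO{\operatorname{SO}}
\def\vol{\operatorname{vol}}
\def\diag{\operatorname{diag}}
\def\ve{\varepsilon}
\def\xibar{\overline\xi}
\def\trans{\,^{\mathrm t}\!}

\title{The weak-coupling limit of the periodic Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the velocity of a classical particle in a periodic array of weak, short-range potentials converges to Brownian motion on the sphere, when the strength and the range of the potentials tend to zero subject to a polynomial constraint. The particle density therefore solves the linear Landau equation, and on longer time scales the heat equation. This holds for every lattice in every dimension $d\geq2$, and the initial condition is the only source of randomness. The diffusion constant is given by a Green-Kubo formula on the space of lattices. In dimension two it is always strictly smaller than for randomly placed scatterers.
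\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kinetic theory has two classical descriptions of a particle that moves among fixed scatterers \cite{Spohn80}. Rare collisions with large deflections should lead to the linear Boltzmann equation, and frequent collisions with small deflections to the linear Landau equation. Both predictions are theorems in random media; see \cite{Gal69,Spohn78,BBS83} for the first and \cite{KP80,DGL87,DR01,KR06,Kir09,BNP14} for the second. For scatterers on a lattice, the first regime was settled by Marklof and Str\"ombergsson \cite{MS10,MS11}, see also Caglioti and Golse \cite{CG10}. There the Boltzmann equation must be replaced by the transport equation of a process with memory. This paper treats the second regime. We show that the Landau equation does hold in a crystal, although with a new coefficient. To our knowledge this is its first derivation from a deterministic periodic Hamiltonian.

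Diffusion of the velocity requires an unbounded number of collisions, whereas the limit theorems of \cite{MS11} concern a fixed number. The known long-time results for periodic scatterers either send the radius to zero first \cite{MT16}, or rest on the uniform hyperbolicity produced by hard scatterers \cite{BS81,SV07,BBT23} or by Coulomb singularities \cite{Knauf87}. A weak differentiable potential offers no such hyperbolicity. Its deflection angle has critical points, and if it is smooth and of fixed range, then KAM theory confines most orbits to invariant tori once the coupling is small \cite{Pos82}. The closest result we know of is the diffusion limit of Blumenthal, De Simoi and Zhang for a slow-fast standard map \cite{BDZ20}. A weak-coupling limit of the quantum periodic Lorentz gas is studied in \cite{GS26}.

To state the results, fix a lattice $\scrL\subset\RR^d$ of covolume one, $d\geq2$, and a potential
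\begin{equation}\label{Wdef}
W(q)=(1-\|q\|^2)_+^k\,a(\|q\|^2),
\end{equation}
where $k\geq3$ is an integer and $a$ is real analytic on $[0,1]$ with $a(1)\neq0$. Thus $W$ is of class $C^{k-1}$ and is supported in the unit ball. It may be attractive, repulsive, or neither. Let $(q(t),v(t))$ be the motion generated by the Hamiltonian
\begin{equation}\label{Ham}
\frac12\|v\|^2+\ve\sum_{m\in\scrL}W\Big(\frac{q-m}\rho\Big).
\end{equation}
At unit speed, the mean time between collisions has order $\rho^{1-d}$. Let $B$ be the open unit ball in $\RR^{d-1}$. A collision with impact parameter $\rho b$, $b\in B$, changes the velocity by approximately $\ve\kappa(b)$, where
\begin{equation}\label{kappadef}
\kappa(b)=-\int_\RR\nabla_bW(t,b)\,dt .
\end{equation}
A change of order one should take about $\ve^{-2}$ collisions. We therefore use the macroscopic coordinates
\begin{equation}
(Q(t),V(t))=\big(\ell^{-1}q(\ell t),\,v(\ell t)\big),\qquad \ell=\rho^{1-d}\ve^{-2}.
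\end{equation}
The initial condition $(Q(0),V(0))$ is drawn from a fixed, absolutely continuous probability measure $\Lambda$ on $\RR^d\times\Sph$. Random curves are compared in the topology of locally uniform convergence.

\subsection{A limiting stochastic process for the velocity}

Write $\Delta$ for the Laplacian on $\Sph$.

\begin{thm}\label{thmLandau}
There are constants $p\geq1$ and $\sigma>0$, depending only on $d$ and $W$, with the following property. Suppose that $\rho\to0$, $\ve\to0$ and
\begin{equation}\label{range}
\rho^d\,\ve^{-(4p+7)}\to0 .
\end{equation}
Then, for every $\scrL$ and $\Lambda$, the curve $(Q(t),V(t))$ converges in law to
\[
\Xi(t)=\Big(Q_0+\int_0^tV_\tau\,d\tau,\;V_t\Big),
\]
where $(Q_0,V_0)$ has law $\Lambda$ and $V_t$ is Brownian motion on $\Sph$ with generator $\sigma\Delta$. If $a$ is constant, one may take $p=k$.
\end{thm}

In particular the particle distribution converges weakly to the solution of the linear Landau equation
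\begin{equation}
(\partial_t+V\cdot\nabla_Q)f=\sigma\Delta_Vf,\qquad f|_{t=0}=\Lambda .
\end{equation}

\begin{remark}
Condition \eqref{range} admits $\ve=\rho^\alpha$ for $0<\alpha<d/(4p+7)$. We do not expect this to be optimal. A deflection of size $\ve$ alters the next collision when $\ve\rho^{1-d}\gg\rho$, which suggests the threshold $\alpha=d$; this is a form of Chirikov's overlap criterion \cite{Chi79}. Our main approximation, Proposition \ref{propCouple}, is valid whenever $\ve/\rho^d\to\infty$. It covers $\ve^{-2}$ collisions only under \eqref{range}, and we have not been able to close this gap. The proof also uses that $W$ vanishes to finite order on the unit sphere.
\end{remark}

The admissible range of $\alpha$ grows with $d$. In high dimension \eqref{Ham} can therefore be a small perturbation of an integrable system in a strong norm, and we obtain diffusion of the action variables for typical initial data.

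\begin{cor}\label{corChirikov}
Let $j\geq2$ be an integer and $d>j(4j+11)$. There are trigonometric polynomials $U_n$ on $\RR^d/\ZZ^d$ with $\|U_n\|_{C^j}\to0$, and times $\ell_n$, such that the following holds. For the Hamiltonian $\frac12\|v\|^2+U_n(q)$, with initial data uniformly distributed on $\RR^d/\ZZ^d\times\Sph$, the curve $t\mapsto v(\ell_nt)$ converges in law to Brownian motion on $\Sph$.
\end{cor}

For perturbations that are small in $C^j$ with $j>2d$, on the other hand, most orbits are quasi-periodic \cite{Pos82}.

\subsection{The diffusion constant}\label{secConst}

Let $X$ be the space of lattices of covolume one in $\RR^d$, and $\mu_X$ its Haar probability measure. Given $z\in B$ and $\scrL'\in X$, let $y=(y_1,y_\perp)$ be the point of $\scrL'$ with least first coordinate in the cylinder $\{y_1>0,\ \|y_\perp-z\|<1\}$, and put $b(\scrL',z)=z-y_\perp$. For each $z$ this function of $\scrL'$ is defined and continuous almost everywhere. Set
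\begin{equation}\label{K0def}
\scrK_0g(z)=\int_Xg(b(\scrL',z))\,d\mu_X(\scrL') .
\end{equation}
This operator commutes with $\mathrm O(d-1)$. It is the transition operator for successive impact parameters in the Boltzmann-Grad limit. In the notation of \cite{MS11} its kernel is $\int_0^\infty\Phi_{\mathbf 0}(\xi,-b,z)\,d\xi$.

\begin{thm}\label{thmConst}
The constant in Theorem \ref{thmLandau} is
\begin{equation}\label{GK}
\sigma=\frac1{2(d-1)}\int_B\kappa\cdot\frac{1+\scrK_0}{1-\scrK_0}\,\kappa\;db .
\end{equation}
If $d=2$, then for every potential \eqref{Wdef}
\begin{equation}\label{strict}
\sigma<\sigma_{\mathrm{ran}}:=\frac1{2(d-1)}\int_B\|\kappa\|^2\,db .
\end{equation}
\end{thm}

Here $\sigma_{\mathrm{ran}}$ is the classical value, which is obtained for Poisson distributed scatterers \cite{DR01}. The memory found in \cite{MS11} thus disappears from the form of the limiting equation but remains visible in its coefficient. We do not know whether \eqref{strict} holds for $d\geq3$.

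\subsection{Long times}

The approximation remains valid far beyond the kinetic time scale, and yields the heat equation.

\begin{thm}\label{thmHeat}
In the setting of Theorem \ref{thmLandau}, let $T\to\infty$ in such a way that
\begin{equation}\label{rangeT}
\ve^2\log T\to0,\qquad T^{2p+3}\rho^d\,\ve^{-(4p+7)}\to0 .
\end{equation}
Then $t\mapsto T^{-1/2}(Q(Tt)-Q(0))$ converges in law to Brownian motion in $\RR^d$ with covariance matrix $\frac2{d(d-1)\sigma}I$.
\end{thm}

The horizon is infinite, but in this range there is no logarithmic correction of the kind found in \cite{SV07,MT16}.

\subsection{Outline of the paper}

Section \ref{secFirst} studies one collision and one free flight. In Section \ref{secLoss} we couple the dynamics, for polynomially many collisions, to a Markov chain in which each flight is tilted by a tiny random angle. As in \cite{MS11} we follow wave fronts from one scatterer to the next; our fronts are a version of the standard pairs of \cite{CD09}. The chain depends on $\rho$, and we do not compare its paths with those of the limit process of \cite{MS11}. Such a comparison would require equidistribution with an error of order $o(\ve^2)$. We use instead that the chain preserves the Liouville measure exactly. Its diffusion limit then follows from a weak convergence argument, modelled on the diffusion approximation of transport equations \cite{BSS84}, in which no rate is needed for the transition kernel. This is done in Section \ref{secConv}. Theorem \ref{thmHeat} is proved in Section \ref{secHeat}, and \eqref{strict} in Section \ref{secPlane}.

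Vectors are rows. Constants $C,c>0$ depend only on $d$, $\scrL$ and $W$ unless stated otherwise, and $\rho$, $\ve$ and $\rho^d/\ve$ are assumed to be small.

\section{A single collision}\label{secFirst}

\subsection{Scattering maps}

Let
\[
\scrM=\{(v,z):v\in\Sph,\ z\in\RR^d,\ z\perp v,\ \|z\|<1\}.
\]
The state $(v,z)$ represents the oriented line $\rho z+\RR v$, relative to the center of a scatterer. Each fiber $\{v=\mathrm{const}\}$ is a copy of $B$. Let $\mu$ be the probability measure under which $v$ is uniform on the sphere and $z$ is uniform in the fiber. Put $J(v,z)=(v,-z)$.

For $h\perp v$, let $E_h$ be the rotation through the angle $\|h\|$ in the plane of $v$ and $h$ that turns $v$ towards $h$. Thus $vE_h=\exp_vh$. Rotations act on $\scrM$ by $(v,z)E=(vE,zE)$.

By conservation of energy and angular momentum, a particle that enters a scatterer along $(v,b)$ leaves it along
\begin{equation}
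S(v,b)=(v,b)E_{\ve\kappa_\ve(b)},\qquad \kappa_\ve(b)=\vartheta_\ve(\|b\|)\frac b{\|b\|},
\end{equation}
where $\ve\vartheta_\ve$ is the signed deflection angle. On each level set of $\|b\|$, the map $S$ is a time map of the geodesic flow of the sphere. Hence $S$ preserves $\mu$, and $JSJ=S^{-1}$.

\begin{lem}\label{lemScat}
A collision lasts a time $O(\rho)$. The maps $\kappa_\ve$ are bounded in $C^2(B)$ and converge uniformly to $\kappa\not\equiv0$. There is $p\geq1$ such that
\begin{equation}\label{sublevel}
\vol\{b\in B:\|D\kappa_\ve(b)^{-1}\|>s^{-1}\}\leq Cs^{1/p}\qquad(s>0).
\end{equation}
If $a$ is constant, this holds with $p=k$.
\end{lem}

\begin{proof}
Rescale to $\rho=1$ and write $W(q)=U(\|q\|^2)$. Consider the orbit that enters the unit ball at $-\gamma e_1+we_2$ with velocity $e_1$, where $\gamma=\sqrt{1-w^2}$. Put $t=\gamma\tau$, $\|q\|^2=x=1-\gamma^2y$ and $q_2=wf$. Using $\|\dot q\|^2=1-2\ve U$, the equations of motion become
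\[
y''=-2+4\ve\,(U(x)+xU'(x)),\qquad f''=-2\ve\gamma^2U'(x)f,
\]
with $(y,y',f,f')=(0,2,1,0)$ at $\tau=0$. For $\ve=0$ the solution is $y=\tau(2-\tau)$, $f=1$. Hence the solution and the exit time $\tau_*$ are analytic in $(\ve,w^2)$ near $\{0\}\times[0,1]$. The deflection angle satisfies
\[
\sin(\ve\vartheta_\ve(w))=\frac{wf'(\tau_*)}\gamma=-2\ve w\gamma\int_0^{\tau_*}U'(1-\gamma^2y)f\,d\tau .
\]
The integrand is $\gamma^{2k-2}$ times an analytic function. It follows that
\[
\kappa_\ve(b)=(1-\|b\|^2)^{k-1/2}\,\Theta(\ve,\|b\|^2)\,b
\]
with $\Theta$ analytic. At $\ve=0$ we recover \eqref{kappadef}, and
\[
\Theta(0,1)=2k\,a(1)\int_0^2(\tau(2-\tau))^{k-1}d\tau\neq0 .
\]
Since $k\geq3$, this proves the first two sentences of the lemma.

The eigenvalues of $D\kappa_\ve$ are $\vartheta_\ve'(w)$ and, if $d\geq3$, $\vartheta_\ve(w)/w$. Near $w=1$ both have modulus at least $c(1-w)^k$. Elsewhere they are analytic in $(\ve,w)$, and for $\ve=0$ they have zeros of finite order only. Let $p\geq k$ bound these orders. Locally in $w$, some derivative of order at most $p$ is then bounded away from zero, uniformly in $\ve$. This gives \eqref{sublevel}. If $a$ is constant then so is $\Theta(0,\cdot)$, and the only zero in $[0,1)$ is a simple zero of $\vartheta_0'$ at $w^2=1/(2k)$.
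\end{proof}

\subsection{Free flights}

Given $x=(v,z)\in\scrM$, write $m_\perp$ for the component of $m$ orthogonal to $v$. The next scatterer on the line $x$ is centered at the point $m=m(x)\in\scrL$ with least $m\cdot v>0$ for which $b=z-\rho^{-1}m_\perp$ has norm less than one. Put
\[
F(x)=(v,b),\qquad \xi(x)=\rho^{d-1}\,m\cdot v .
\]
We call the segment from $\rho z$ to $m+\rho b$ the \emph{flight} of $x$. The successive outgoing lines of a particle form an orbit of $S\circ F$.

\begin{lem}\label{lemFlight}
For almost every $v$, the map $F$ is a volume-preserving bijection of the fiber modulo null sets, $JFJ=F^{-1}$, and the mean of $\xi$ over the fiber is $\xibar:=1/\vol B$. Moreover, for $0<t<1$,
\begin{equation}\label{tails}
\mu(\xi<t)\leq Ct,\qquad \int_{\xi>1/t}\xi\,d\mu\leq Ct,
\end{equation}
and the flight passes within $(1+t)\rho$ of $\scrL\setminus\{0,m\}$ with $\mu$-probability at most $Ct$.
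\end{lem}

\begin{proof}
For almost every $v$, the linear flow in direction $v$ on $\RR^d/\scrL$ is minimal. The disc $\{\rho z\}$ is a cross section, with return map $F$ and return time $m\cdot v$. So $F$ preserves volume and the flights tile the torus, which gives the mean of $\xi$. The symmetry $q\mapsto m-q$ of $\scrL$ gives $JFJ=F^{-1}$.

A flight that passes within $(1+t)\rho$ of a third lattice point crosses the annulus of radii $\rho$ and $(1+t)\rho$ around the disc. The flow preserves transverse volume, and each point of the annulus lies on at most one flight. This proves the last claim.

A given $m$ can be reached only from a set of directions of measure $O((\rho/\|m\|)^{d-1})$. Summing over $0<\|m\|\leq2t\rho^{1-d}$ gives the first bound in \eqref{tails}. For the second we use \cite[Theorem B]{BGW98}: for a uniformly random point and direction, the free path exceeds $\rho^{1-d}y$ with probability $O(1/y)$. (This is stated for $\ZZ^d$, and extends to $\scrL$ by a linear change of coordinates.) By the tiling, $\int(\xi-y)_+\,d\mu\leq C/y$ for $y\geq\frac12$. Finally $\xi\leq2(\xi-y)_+$ when $\xi>2y$.
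\end{proof}

\subsection{Small caps of directions}

The following parameters are fixed for the rest of the paper:
\begin{equation}\label{param}
r=\rho^d,\qquad \Omega=\frac\ve r=\delta^{-(2p+3)},\qquad L=\delta^{-2},\qquad s=\delta^p,\qquad \eta=\delta^{p+1}.
\end{equation}
The second equation defines $\delta$. Note that
\begin{equation}\label{rel}
\Omega s\eta=L,\qquad \eta/s=\delta,\qquad r\leq\delta^{2p+3}\leq\eta/L .
\end{equation}
Condition \eqref{range} says that $\ve^{-2}\delta\to0$. The second condition in \eqref{rangeT} says that $T\ve^{-2}\delta\to0$.

Let $\scrH_v=\{h\perp v:\|h\|\leq L\}$, and let $\varpi$ be its normalized Lebesgue measure. We shall tilt lines by the rotations $E_{rh}$, $h\in\scrH_v$. Relative to a point $m\in\scrL$, the line $(v,z)E_{rh}$ has coordinates $(v,z+\pi_m(h))E_{rh}$, where
\[
\pi_m(h)=-\frac{(mE_{rh}^{-1})_\perp}\rho
=-\frac{m_\perp}\rho+\rho^{d-1}(m\cdot v)\frac{\sin r\|h\|}{r\|h\|}\,h+\frac{m_\perp\cdot h}\rho\,\frac{1-\cos r\|h\|}{\|h\|^2}\,h .
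\]
Suppose that $\|\pi_m(h_0)\|\leq2$ and $\xi:=\rho^{d-1}m\cdot vE_{rh_0}\geq\delta$ for some $h_0\in\scrH_v$. Then $\|m_\perp\|\leq\rho(2+\xi L)$, and so $D\pi_m=\xi I+O((1+\xi)r^2L^2)$. Since $r\leq\delta^5$, we obtain
\begin{equation}\label{Dpi}
D\pi_m=\xi\,(I+O(r))\qquad\text{on all of }\scrH_v .
\end{equation}

Put $g_\rho=\diag(\rho^{d-1},\rho^{-1},\ldots,\rho^{-1})$. For $R\in\SO(d)$ and $h\in\scrH_{e_1}$ let
\[
\scrL_{R,h}=\scrL RE_{rh}^{-1}g_\rho\in X .
\]
Let $v=e_1R^{-1}$, and identify $v^\perp$ with $\RR^{d-1}$ by means of $R$. Then a point $m\in\scrL$ has coordinates $(\rho^{d-1}m\cdot vE_{rh},-\pi_m(h))$ in $\scrL_{R,h}$. In particular
\begin{equation}\label{Fb}
F\big((v,z)E_{rh}\big)=\big(v,b(\scrL_{R,h},z)\big)E_{rh}.
\end{equation}

\begin{lem}\label{lemCaps}
Let $f\in C_c^\infty(X)$, $\theta>0$ and $L'\in\{L/2,L\}$. The set of $R\in\SO(d)$ for which the mean of $f(\scrL_{R,h})$ over $\|h\|\leq L'$ differs from $\int f\,d\mu_X$ by more than $\theta$ has Haar measure $O_{f,\theta}(\delta)$.
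\end{lem}

\begin{proof}
Let $n(h)=\left(\begin{smallmatrix}1&h\\0&I\end{smallmatrix}\right)$, and let $\bar f(\scrL')$ be the mean of $f(\scrL'n(h))$ over $\|h\|\leq L'$. Multiplying out, we find $g_\rho^{-1}E_{rh}^{-1}g_\rho=n(-h)(I+O(r^2L^3))$. So the mean in the lemma is $\bar f(\scrL Rg_\rho)+o(1)$.

We use the following decay of matrix coefficients:
\[
\Big|\int_Xf(\scrL'n(h))f(\scrL')\,d\mu_X(\scrL')-\Big(\int f\,d\mu_X\Big)^2\Big|\leq C_f(1+\|h\|)^{-1/2}.
\]
It holds with any exponent less than one, by \cite{Oh02} for $d\geq3$, and for $d=2$ by \cite{Rat87} and the absence of exceptional eigenvalues on the modular surface. Averaging it shows that $\bar f$ has variance $O_f(L^{-1/2})=O_f(\delta)$ with respect to $\mu_X$.

We now thicken the orbit $\scrL\SO(d)$, following Margulis \cite{Mar04}. Let $\scrN$ be the closed $\gamma$-neighborhood of the identity in the group of matrices $Y=\left(\begin{smallmatrix}y&0\\ \trans c&M\end{smallmatrix}\right)\in\SL(d,\RR)$. The matrix $g_\rho^{-1}Yg_\rho$ is obtained from $Y$ by replacing $c$ with $rc$. For $Y\in\scrN$ and $\|h\|\leq L$ we therefore have
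\[
g_\rho^{-1}Yg_\rho\,n(h)=n(h^*)\,(I+O(\gamma)),\qquad h^*=yh\,(M+r\trans c\,h)^{-1}.
\]
The map $h\mapsto h^*$ fixes $0$ and has derivative $I+O(\gamma)$. Hence
\[
\bar f(\scrL RYg_\rho)=\bar f(\scrL Rg_\rho)+O_f(\gamma).
\]
Fix $\gamma$ so that this error is less than $\theta/3$. The map $(R,Y)\mapsto RY$ is a submersion into $\SL(d,\RR)$. So if $R$ and $Y\in\scrN$ are independent and Haar distributed, then $\scrL RY$ has a density at most $C_\gamma$ with respect to $\mu_X$. The same is true of $\scrL RYg_\rho$, because $\mu_X$ is invariant. The lemma now follows from Chebyshev's inequality.
\end{proof}

\section{Loss of memory}\label{secLoss}

\subsection{An auxiliary Markov chain}

Given $x=(v,z)$, choose $h\in\scrH_v$ with law $\varpi$, and define $m$, $\xi$, $b$ by
\begin{equation}\label{step}
m=m(xE_{rh}),\qquad \xi=\xi(xE_{rh}),\qquad F(xE_{rh})=(v,b)E_{rh}.
\end{equation}
If $x$ has law $\mu$, then so does $xE_{rh}$, by rotation invariance.

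\begin{lem}\label{lemDoeblin}
There is $c_0\in(0,1)$ such that, for all $v$ outside a set of measure $O(\delta)$ and all $z$, the law of $b$ dominates $c_0$ times the uniform probability measure on the fiber.
\end{lem}

\begin{proof}
Let $\gamma=10^{-d}$. Let $\scrO\subset X$ be the set of lattices that contain a point $y$ with $\gamma<y_1<2\gamma$ and $\|y_\perp\|<\gamma$, and have no points other than $0$ and $y$ in $[0,y_1]\times5\overline B$. This set is open. It contains $\lambda\ZZ\times\lambda^{-1/(d-1)}\ZZ^{d-1}$ for $\lambda=3\gamma/2$. Apply Lemma \ref{lemCaps} to a nonzero function $f\geq0$ supported in $\scrO$. For $v=e_1R^{-1}$ outside a set of measure $O(\delta)$, we get $\scrL_{R,h}\in\scrO$ for a set of $h$ with $\|h\|\leq L/2$ and of volume at least $cL^{d-1}$.

For each such $h$, the point $y$ comes from a vector $m\in\scrL$. By \eqref{Dpi}, a given $m$ arises for a set of $h$ of volume $O(1)$. So there are at least $cL^{d-1}$ distinct vectors $m$. For each of them, no further lattice point lies within $2\rho$ of the segment $[0,m]$. By \eqref{Dpi} again, $h\mapsto z+\pi_m(h)$ maps a subset of $\scrH_v$ onto the whole fiber, with Jacobian $O(1)$. All the corresponding flights stay within $\rho$ of $[0,m]$, and hence end at $m$. Each $m$ therefore contributes at least $cL^{1-d}$ to the density of $b$.
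\end{proof}

Call $v$ \emph{regular} if it satisfies the conclusion of the lemma. One step of our chain is defined as follows. Starting from $x=(v,z)$, choose $h$ and form \eqref{step}. If $v$ is not regular, replace $b$ by an independent uniform point of the fiber. The new state is $S(v,b)$. We denote the successive data by $x_n=(v_n,z_n)$, $h_n$, $m_n$, $\xi_n$, $b_n$.

Define operators on functions on $\scrM$ by
\[
\scrK g(x)=\EE_x\,g(v,b),\qquad Sg=g\circ S,\qquad P=\scrK S .
\]
Thus $P$ is the transition operator of the chain. Let $\Pi$ be the average over fibers. By Lemmas \ref{lemFlight} and \ref{lemDoeblin}, $\scrK$ acts on each fiber as a doubly stochastic operator that dominates $c_0\Pi$. Hence $\Pi\scrK=\scrK\Pi=\Pi$, and for $1\leq q\leq\infty$
\begin{equation}\label{gap}
\|\scrK g\|_q,\ \|\scrK^*g\|_q\leq(1-c_0)\|g\|_q\qquad\text{if }\Pi g=0 .
\end{equation}
For the limiting operator $\scrK_0$, a spectral gap was proved in \cite{MT16}. The measure $\mu$ is stationary for $P$, and from now on $x_0$ has law $\mu$. Then $\EE(\xi_n\mid v_n)=\xibar$, and $\xi_n$ satisfies \eqref{tails}. We let $\scrK_0$ act on each fiber through an isometry with $B$.

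\begin{lem}\label{lemStrong}
Both $\scrK$ and $\scrK^*$ converge strongly to $\scrK_0$ on $L^2(\mu)$. In particular $\scrK_0$ is self-adjoint and satisfies \eqref{gap} for $q=2$.
\end{lem}

\begin{proof}
By Lemma \ref{lemCaps}, the law of $\scrL_{R,h}$ under $\varpi$ converges weakly to $\mu_X$, in probability with respect to $R$. Fix $z\in B$. Since $b(\cdot,z)$ is continuous almost everywhere, \eqref{Fb} shows that the law of $b$ converges in the same sense to that of $b(\scrL',z)$. Hence $\scrK g\to\scrK_0g$ in measure for every uniformly continuous $g$. As $\scrK$ is a contraction in $L^2$ and in $L^\infty$, the convergence is strong. Finally, $JFJ=F^{-1}$ gives $\scrK^*=J\scrK J$, and $\scrK_0$ commutes with $J$.
\end{proof}

\subsection{Propagation of wave fronts}

Let $A\geq10$ be a constant, to be fixed below. A \emph{front} at $x=(v,z)$ is a $C^1$ map $\zeta$ from $\scrH_v$ to the fiber over $v$ such that
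\[
\|\zeta-z\|\leq A\eta,\qquad\|D\zeta\|\leq A\eta/L .
\]
It parametrizes the family of lines $\Gamma_\zeta(h)=(v,\zeta(h))E_{rh}$.

Consider a step of the chain from $x$, with tilt $\tilde h$ and data $m$, $\xi$, $\tilde b$. We call it \emph{good} if
\begin{enumerate}
\item[(i)] $v$ is regular, $\|\tilde h\|\leq L-1$ and $\xi\geq\delta$;
\item[(ii)] $\|\tilde b\|<1-10\eta$ and $\|D\kappa_\ve(\tilde b)^{-1}\|\leq s^{-1}$;
\item[(iii)] the flight of $xE_{r\tilde h}$ has distance greater than $(1+2A\eta)\rho$ from $\scrL\setminus\{0,m\}$.
\end{enumerate}
By Lemmas \ref{lemScat}, \ref{lemFlight} and \ref{lemDoeblin}, each step of the stationary chain is good with probability $1-O(\delta)$.

\begin{lem}\label{lemFront}
The constant $A$ can be chosen so that the following holds. Let $\zeta$ be a front at $x$. For every good step from $x$ to $x'=(v',z')$ there are a front $\zeta'$ at $x'$ and an embedding $\iota_{\tilde h}:\scrH_{v'}\to\scrH_v$ such that, for all $h'\in\scrH_{v'}$ and $h=\iota_{\tilde h}(h')$,
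\[
m(\Gamma_\zeta(h))=m,\qquad S\circ F(\Gamma_\zeta(h))=\Gamma_{\zeta'}(h').
\]
Moreover, as measures on $\scrH_v$,
\begin{equation}\label{dom}
\int_{\tilde h\text{ good}}(\iota_{\tilde h})_*\varpi\;d\varpi(\tilde h)\leq(1+C\delta)\,\varpi .
\end{equation}
\end{lem}

\begin{proof}
We take $\delta$ small in terms of $A$. The constants below are then independent of $A$.

\emph{Step 1: The flight.} Put $\beta=\zeta+\pi_m$. By \eqref{Dpi} and $\xi\geq\delta$,
\begin{equation}\label{Dbeta}
D\beta=\xi(I+O(\delta)),\qquad\|\beta(\tilde h)-\tilde b\|\leq A\eta .
\end{equation}
Hence $\beta$ is injective, and it maps the unit ball about $\tilde h$ onto a set that contains the ball of radius $\delta/2$ about $\beta(\tilde h)$. This set includes $\scrB=\{b:\|b-\tilde b\|\leq10\eta\}$. Let $h(b)$ be the inverse of $\beta$ on $\scrB$. Then $\|Dh\|\leq2/\delta$.

For $b\in\scrB$ and $h=h(b)$, consider the segment from $\rho\zeta(h)E_{rh}$ to $m+\rho bE_{rh}$. Its endpoints are within $2A\eta\rho$ of those of the flight of $xE_{r\tilde h}$. By (ii) and (iii) it is therefore the flight of $\Gamma_\zeta(h)$. Since $S$ commutes with rotations,
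\begin{equation}\label{image}
S\circ F(\Gamma_\zeta(h))=S(v,b)E_{rh}.
\end{equation}

\emph{Step 2: The collision.} Let $e(b)=\exp_v(\ve\kappa_\ve(b))$, so that $v'=e(\tilde b)$. Put $M=\ve^{-1}De(\tilde b):v^\perp\to v'^\perp$. Then $\|M\|\leq C$ and $\|M^{-1}\|\leq2/s$. By Lemma \ref{lemScat},
\begin{equation}\label{De}
De(b)=\ve(M+O(\eta))\qquad\text{for }\|b-\tilde b\|\leq20\eta .
\end{equation}
We express the outgoing velocity in \eqref{image} in the coordinates of $\scrH_{v'}$:
\[
H(b)=r^{-1}\exp_{v'}^{-1}\big(e(b)E_{rh(b)}\big),\qquad b\in\scrB .
\]
Then $\|H(\tilde b)\|\leq L$. By \eqref{De} and \eqref{rel},
\begin{equation}\label{DH}
DH=\Omega\big(M+O(\eta+rL)\big)+O(1/\delta)=\Omega M\circ(I+O(\delta)).
\end{equation}
So $H$ is injective, and $H(\scrB)$ contains the ball about $H(\tilde b)$ of radius $\frac14\Omega s\cdot10\eta=\frac52L$. In particular it contains $\scrH_{v'}$. The inverse $b(h')$ satisfies $\|Db\|\leq4/(\Omega s)=4\eta/L$.

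Set $\iota_{\tilde h}(h')=h(b(h'))$. With $b=b(h')$ and $h=h(b)$, define $\zeta'$ by
\[
(v',\zeta'(h'))=S(v,b)\,E_{rh}\,E_{rh'}^{-1},
\]
where the last rotation is based at $v'$. The map $S$ has bounded derivative, so
\[
\|\zeta'-z'\|\leq C(\eta+rL)\leq C\eta,\qquad
\|D\zeta'\|\leq C\Big(\frac\eta L+\frac r\delta\,\frac\eta L+r\Big)\leq C\frac\eta L .
\]
Thus $\zeta'$ is a front at $x'$, provided that $A$ exceeds these constants.

\emph{Step 3: Proof of \eqref{dom}.} Fix $h\in\scrH_v$, and let $G$ be the set of good $\tilde h$ for which $h$ lies in the image of $\iota_{\tilde h}$. All $\tilde h\in G$ have the same $m$, namely $m(\Gamma_\zeta(h))$. Their impact parameters $\tilde b=z+\pi_m(\tilde h)$ lie within $10\eta$ of $\beta(h)$. By \eqref{Dpi} and \eqref{De}, the map $\tilde h\mapsto v'=e(\tilde b)$ is therefore injective on $G$, with Jacobian
\[
j(\tilde h)=(1+O(\delta))(\ve\xi)^{d-1}|\det M| .
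\]
Its image lies in the cap of angular radius $rL$ about the velocity of $S\circ F(\Gamma_\zeta(h))$. By \eqref{Dbeta} and \eqref{DH}, the density of $(\iota_{\tilde h})_*\varpi$ with respect to $\varpi$ at $h$ is
\[
(1+O(\delta))(\Omega\xi)^{d-1}|\det M|=(1+O(\delta))\,r^{1-d}j(\tilde h).
\]
The integral of this quantity over $G$ with respect to $\varpi$ is at most $(1+O(\delta))r^{1-d}$ times the area of the cap, divided by $\vol\scrH_v$. This is at most $1+C\delta$.
\end{proof}

\subsection{The main proposition}

Let $x_0^*$ have law $\mu$, and let $x_n^*=(v_n^*,z_n^*)=(S\circ F)^nx_0^*$ be its orbit.

\begin{prop}\label{propCouple}
For every $N$, the point $x_0^*$ can be coupled with the stationary chain so that, with probability at least $1-CN\delta$,
\begin{equation}\label{shadow}
m(x_n^*)=m_n,\qquad\|v_n^*-v_n\|\leq rL\qquad(0\leq n<N).
\end{equation}
\end{prop}

\begin{proof}
Suppose the first $N$ steps of the chain are good. Starting from the constant front $\zeta_0\equiv z_0$, Lemma \ref{lemFront} produces fronts $\zeta_n$ at $x_n$ and embeddings $\iota_0,\ldots,\iota_{N-1}$. Let $\nu$ be the image of $\varpi$ under $\Gamma_{\zeta_0}\circ\iota_0\circ\cdots\circ\iota_{N-1}$. Then $\nu$-almost every $x_0^*$ satisfies \eqref{shadow}. Put $\nu=0$ if one of the steps is not good.

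Now integrate out $h_{N-1},\ldots,h_0$ in this order, using \eqref{dom} each time. This gives
\[
\EE\nu\leq(1+C\delta)^N\,\EE(\Gamma_{\zeta_0})_*\varpi=(1+C\delta)^N\mu .
\]
Consider the measure on pairs (path, $x_0^*$) obtained by sampling the path, then sampling $x_0^*$ from $\nu$, and multiplying by $(1+C\delta)^{-N}$. Its marginals are dominated by the law of the chain and by $\mu$, respectively. Its mass is at least $1-CN\delta$. Any such measure is dominated by a coupling.
\end{proof}

\section{Convergence to the stochastic process $\Xi(t)$}\label{secConv}

In this section and the next, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ applied to functions refer to $L^2(\mu)$. Functions on $\Sph$ are regarded as functions on $\scrM$.

\subsection{Two lemmas}

The first lemma uses the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ88}.

\begin{lem}\label{lemSums}
Let $g_n=g(x_n,h_n,b_n)$ satisfy $\EE(g_n\mid v_n)=0$. Then, for $q\in\{2,4\}$,
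\[
\EE\max_{n\leq N}\Big|\sum_{j<n}g_j\Big|^q\leq CN^{q/2}\,\EE|g_0|^q .
\]
Moreover, for $|\phi|\leq1$ and $N\geq2$,
\begin{equation}\label{xisum}
\EE\max_{n\leq N}\Big|\sum_{j<n}(\xi_j-\xibar)\phi(v_j)\Big|\leq C\sqrt{N\log N}.
\end{equation}
\end{lem}

\begin{proof}
Put $\bar g(x)=\EE_xg_0$, so that $\Pi\bar g=0$. By \eqref{gap}, the function $\chi=(1-\scrK\scrK^*)^{-1}\bar g$ satisfies $\|\chi\|_q\leq C\|\bar g\|_q$. With $\hat x_n=(v_n,b_n)$ we have
\[
g_n=\big[g_n-\bar g(x_n)+\scrK^*\chi(\hat x_n)-\scrK\scrK^*\chi(x_n)\big]+\big[\chi(x_n)-\scrK^*\chi(\hat x_n)\big].
\]
The first brackets are martingale differences. The sequence $x_0,\hat x_0,x_1,\hat x_1,\ldots$ is Markov and all its marginals equal $\mu$, so the backward transition from $\hat x_n$ to $x_n$ is given by $\scrK^*$. The second brackets are therefore martingale differences in reversed time. The inequalities of Doob and Burkholder prove the first claim.

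For \eqref{xisum}, split $\xi_j$ according to whether $\xi_j\leq N$, and center each part by its conditional mean given $v_j$. By \eqref{tails}, the first part has second moment $O(\log N)$ and the second has absolute mean $O(1/N)$.
\end{proof}

\begin{lem}\label{lemPoinc}
For every $\phi\in L^2(\Sph)$ there is a smooth function $\tilde\phi$ with the same mean such that
\[
\|\phi-\tilde\phi\|+\ve\|\nabla\tilde\phi\|\leq C\|(1-\Pi)S\phi\| .
\]
\end{lem}

\begin{proof}
The functions $|\vartheta_\ve|$ are uniformly Lipschitz, vanish at $0$, and exceed some fixed $2\gamma>0$ somewhere. Hence, for uniform $b$, the law of $\kappa_\ve(b)$ dominates $c$ times Lebesgue measure on the ball of radius $2\gamma$. Writing the variance over a fiber as a double integral, we get
\[
\|(1-\Pi)S\phi\|^2\geq c\,\ve^{1-d}\iint_{\operatorname{dist}(v',v'')\leq\gamma\ve}|\phi(v')-\phi(v'')|^2\,dv'dv'' .
\]
Let $\tilde\phi(v')=\int\psi(v',v'')\phi(v'')\,dv''$. Here $\psi$ is a smooth probability kernel that depends only on the distance, is supported at distance at most $\gamma\ve$, and satisfies $\psi+\ve\|\nabla\psi\|\leq C\ve^{1-d}$. Both $\tilde\phi-\phi$ and $\nabla\tilde\phi$ are integrals against $\phi(v'')-\phi(v')$. The claim follows from the Cauchy-Schwarz inequality.
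\end{proof}

We also record two consequences of \eqref{gap}. For every $u\in L^2(\mu)$,
\begin{equation}\label{energy}
\|u\|^2-\|Pu\|^2\geq c_0\|(1-\Pi)Su\|^2,\qquad\|(1-\Pi)Pu\|\leq\|(1-\Pi)Su\| .
\end{equation}

\subsection{Convergence of the transition operators}

Define $\sigma$ by \eqref{GK}, and put $\sigma_*=\xibar\sigma$. Since $\kappa$ is odd, $\Pi\kappa=0$. Lemma \ref{lemStrong} thus shows that $\sigma$ is well defined and positive.

\begin{prop}\label{propSemi}
For every $f\in L^2(\Sph)$ we have $\|P^nf-e^{n\ve^2\sigma_*\Delta}f\|\to0$, uniformly for $n\ve^2$ in bounded sets.
\end{prop}

\begin{proof}
Let $u\in L^2(\mu)$ be the solution of
\begin{equation}\label{res}
u-\ve^{-2}(P-1)u=f .
\end{equation}
We first show that $u\to(1-\sigma_*\Delta)^{-1}f$ in $L^2(\mu)$. Implied constants may depend on $f$.

\emph{Step 1: A priori bounds.} Since $P$ is a contraction, $\|u\|\leq\|f\|$. Hence $\|Pu-u\|=O(\ve^2)$. By \eqref{energy}, both $(1-\Pi)Su$ and $(1-\Pi)u$ have norm $O(\ve)$. So does
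\[
Su-u=(1-\scrK)(1-\Pi)Su+(Pu-u).
\]
Write $u=\bar u+\ve w$ with $\bar u=\Pi u$. Then $w$ and $G=\ve^{-1}(S\bar u-\bar u)$ are bounded in $L^2$. In particular $\|(1-\Pi)S\bar u\|=O(\ve)$. By Lemma \ref{lemPoinc} and Rellich's theorem, every sequence of parameters has a subsequence along which
\[
\bar u\to u_0\in H^1(\Sph)\ \text{ strongly in }L^2,\qquad w\to w_0\ \text{ weakly},\qquad\Pi w_0=0 .
\]

\emph{Step 2: The corrector.} Let $Z$ be the vector field on $\scrM$ that generates the flow $(v,z)\mapsto(v,z)E_{t\kappa(z)}$. This flow preserves $\mu$. For $g\in C^1(\overline\scrM)$ we have $\ve^{-1}(S^{-1}g-g)\to-Zg$ uniformly, and so
\[
\langle G,g\rangle=\langle\bar u,\ve^{-1}(S^{-1}g-g)\rangle\to-\langle u_0,Zg\rangle=\langle\kappa\cdot\nabla u_0,g\rangle .
\]
Thus $G\to\kappa\cdot\nabla u_0$ weakly. As $\scrK\bar u=\bar u$, equation \eqref{res} gives $w-\scrK Sw-\scrK G=O(\ve)$. We have $\scrK^*\to\scrK_0$ and $S^*\to1$ strongly, so we may pass to the weak limit. The result is $w_0-\scrK_0w_0=\scrK_0(\kappa\cdot\nabla u_0)$, that is,
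\[
w_0=\chi\cdot\nabla u_0,\qquad\chi=(1-\scrK_0)^{-1}\scrK_0\kappa .
\]

\emph{Step 3: The limit equation.} Let $\phi\in C^\infty(\Sph)$. Since $\scrK^*\phi=\phi$, equation \eqref{res} yields
\[
\langle u-f,\phi\rangle=\big\langle\bar u,\ve^{-2}\Pi(S^{-1}\phi-\phi)\big\rangle+\big\langle w,\ve^{-1}(S^{-1}\phi-\phi)\big\rangle .
\]
Here $S^{-1}\phi(v,z)=\phi(\exp_v(-\ve\kappa_\ve(z)))$. We expand to second order. The maps $\kappa_\ve$, $\kappa$ and $\chi$ are $\mathrm O(d-1)$-equivariant, so their means vanish and the means of their tensor products are scalar matrices. The right hand side therefore tends to
\[
\frac{\langle\kappa,\kappa\rangle}{2(d-1)}\langle u_0,\Delta\phi\rangle-\langle\chi\cdot\nabla u_0,\kappa\cdot\nabla\phi\rangle
=\frac{\langle\kappa+2\chi,\kappa\rangle}{2(d-1)}\langle u_0,\Delta\phi\rangle=\sigma_*\langle u_0,\Delta\phi\rangle .
\]
Hence $u_0=(1-\sigma_*\Delta)^{-1}f$, whatever the subsequence.

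\emph{Step 4: Conclusion.} It suffices to prove the proposition for a spherical harmonic $Y$, say with $\sigma_*\Delta Y=-\lambda Y$. Take $f=(1+\lambda)Y$ in \eqref{res}. Then $u\to Y$, and
\[
Pu=(1-\lambda\ve^2)u+\ve^2(1+\lambda)(u-Y).
\]
Iterating, we obtain $\|P^nu-(1-\lambda\ve^2)^nu\|\leq n\ve^2(1+\lambda)\|u-Y\|$, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thmLandau}}\label{secProof}

The proof also establishes \eqref{GK}.

\emph{Step 1: The initial condition.} By approximation in $L^1$ and linearity, we may assume that the density of $\Lambda$ is a product of a continuous, compactly supported function of $Q$ and a continuous function $\lambda(V)$. We normalize $\lambda$ to have mean one. Up to $o(1)$ in total variation, $q(0)$ is then the sum of a random lattice vector and an independent uniform point of a fundamental cell. By periodicity, it is enough to study $(Q(t)-Q(0),V(t))$ when $q(0)$ is uniform on $\RR^d/\scrL$.

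With probability $1-O(r)$ the particle starts outside the scatterers. By the tiling in Lemma \ref{lemFlight}, it starts on the flight of a state $x_0^*$ whose law has density $\psi^*=\xi(x_0^*)\lambda(v_0^*)/\xibar$ with respect to $\mu$.

Apply Proposition \ref{propCouple} with $N$ a large multiple of $\ve^{-2}$, so that $N\delta\to0$. Put $\psi=\xi_0\lambda(v_0)/\xibar$. By \eqref{tails}, $\psi^*$ and $\psi$ are uniformly integrable, and so \eqref{shadow} gives $\EE|\psi^*-\psi|\to0$. We may therefore work with the stationary coupling, weighted by $\psi$. Events whose unweighted probability tends to zero remain negligible.

\emph{Step 2: The velocities of the chain.} We have $v_{n+1}-v_n=\ve\kappa_\ve(b_n)+O(\ve^2)$. Lemma \ref{lemSums} gives $\EE\|v_n-v_{n'}\|^4\leq C(\ve^2|n-n'|)^2$ whenever $\ve^2|n-n'|\leq1$. The linearly interpolated curves $t\mapsto v_{t/\ve^2}$ are thus tight.

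Let $\phi_i$ be finitely many continuous functions and $t_i>0$. By Proposition \ref{propSemi} and the Markov property,
\[
\EE\Big(\prod_i\phi_i(v_{\lfloor t_i/\ve^2\rfloor})\Bigm|x_1\Big)
\]
differs by $o(1)$ in $L^2$ from the corresponding expectation for Brownian motion with generator $\sigma_*\Delta$, started at $v_1$. The weight $\psi$ depends only on the first step. Also $\EE(\psi\mid v_0)=\lambda(v_0)$ and $v_1=v_0+O(\ve)$. Hence, under the weight $\psi$, the curves converge to this Brownian motion with initial density $\lambda$. Without the weight they converge to its stationary version.

\emph{Step 3: Times and positions.} Let $t_n$ be the macroscopic time at which the particle leaves its $n$th scatterer. On the event \eqref{shadow}, for $1\leq n<N$,
\[
t_n=\ve^2\sum_{j<n}\xi_j+O(\mathcal E),\qquad Q(t_n)-Q(0)=\ve^2\sum_{j<n}\xi_jv_j+O(\mathcal E),
\]
where $\mathcal E=\ve^2\xi_0+rL\,\ve^2\sum_{j<N}(1+\xi_j)$. Since $rL\leq\delta$, we have $\EE\mathcal E\to0$. By \eqref{xisum},
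\begin{equation}\label{timepos}
t_n=\xibar\ve^2n+O(\mathcal E'),\qquad Q(t_n)-Q(0)=\xibar\ve^2\sum_{j<n}v_j+O(\mathcal E'),
\end{equation}
uniformly in $n<N$, where $\EE\mathcal E'\leq C\ve^2\sqrt{N\log N}+o(1)$. For the present $N$ this tends to zero. Between $t_n$ and $t_{n+1}$ the velocity is $v_n+O(\ve)$. So $V(t)$ converges to Brownian motion with generator $\sigma_*\Delta/\xibar=\sigma\Delta$. Since $Q(t)-Q(0)=\int_0^tV(\tau)\,d\tau$, the theorem follows. \qed

\begin{proof}[Proof of Corollary \ref{corChirikov}]
Take $\scrL=\ZZ^d$, $W=(1-\|q\|^2)_+^{j+1}$ and $\ve=\rho^\alpha$ with $j<\alpha<d/(4j+11)$. Then $p=j+1$ is admissible and \eqref{range} holds. The potential in \eqref{Ham} has $C^j$ norm $O(\rho^{\alpha-j})$. The proof above applies to initial data that are uniform on the torus. For each $\rho=1/n$, approximate the potential in $C^j$ by a trigonometric polynomial $U_n$, so closely that both the $C^j$ distance and the distance between the two flows up to time $n\ell$ are at most $1/n$.
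\end{proof}

\section{Convergence to Brownian motion in space}\label{secHeat}

\begin{lem}\label{lemExp}
If $u\in L^2(\mu)$ has mean zero, then $\|P^nu\|\leq Ce^{-c\ve^2n}\|u\|$.
\end{lem}

\begin{proof}
Put $\theta^2=\|u\|^2-\|P^2u\|^2$ and $u_1=Pu$. Apply \eqref{energy} to $u$ and to $u_1$. This shows that $(1-\Pi)u_1$ and $(1-\Pi)Su_1$ have norm $O(\theta)$, and hence so does $(1-\Pi)S\Pi u_1$. Lemma \ref{lemPoinc} and the Poincar\'e inequality on the sphere give $\|\Pi u_1\|\leq C\theta/\ve$. Therefore $\|u\|^2\leq\|u_1\|^2+\theta^2\leq C\theta^2/\ve^2$, that is, $\|P^2u\|^2\leq(1-c\ve^2)\|u\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmHeat}]
Repeat Steps 1 and 3 of Section \ref{secProof}, with $N$ a large multiple of $T\ve^{-2}$. By \eqref{rangeT} we have $N\delta\to0$, and the error in \eqref{timepos} satisfies $\EE\mathcal E'=o(\sqrt T)$. In particular $\max_n(t_{n+1}-t_n)=o(\sqrt T)$ in probability. It is therefore enough to show that, under the weight $\psi$,
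\begin{equation}\label{FCLT}
t\mapsto T^{-1/2}\ve^2\sum_{n<tT\ve^{-2}}v_n
\end{equation}
converges to Brownian motion with covariance $\frac2{d(d-1)\sigma_*}I$. Indeed, by \eqref{timepos} the return to macroscopic time and position multiplies this covariance by $\xibar$.

We may drop the weight. After truncating $\psi$, the state $x_1$ has a bounded density. By Lemma \ref{lemExp}, the law of $x_n$ at $n=\lfloor T^{1/3}\ve^{-2}\rfloor$ is then within $o(1)$ of $\mu$ in total variation. The earlier terms contribute only $O(T^{-1/6})$ to \eqref{FCLT}.

For the stationary chain we use the martingale approximation of Gordin and Lif\v sic \cite{GL78}. Apply $P$ to the coordinate function $v$, and put $g=\ve^2\sum_{n\geq0}P^nv$. We have $\Delta v=-(d-1)v$. Proposition \ref{propSemi} and Lemma \ref{lemExp} thus give
\[
g\to g_0:=\frac v{(d-1)\sigma_*}\qquad\text{in }L^2(\mu).
\]
Let $n_0=\lfloor\ve^{-2}\rfloor$. The random vectors
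\[
M_j=\ve^2\sum_{jn_0\leq n<(j+1)n_0}v_n+g(x_{(j+1)n_0})-g(x_{jn_0})
\]
form a stationary sequence of martingale differences. As $g_0$ is bounded, $\|g\|^2$ and $\|M_0\|^2$ are uniformly integrable. This has two consequences: the Lindeberg condition holds, and $\max_{j\leq CT}\|g(x_{jn_0})\|=o(\sqrt T)$ in probability.

By Step 2 of Section \ref{secProof}, $M_0$ converges in law to $\int_0^1V_t\,dt+g_0(V_1)-g_0(V_0)$, where $V_t$ is stationary with generator $\sigma_*\Delta$. By It\^o's formula, the covariance of this limit is
\[
\frac{2\sigma_*}{(d-1)^2\sigma_*^2}\,\EE(I-V_0\otimes V_0)=\frac2{d(d-1)\sigma_*}\,I .
\]
The conditional covariance of $M_j$ given the past is a uniformly integrable function of $x_{jn_0}$. By truncation and Lemma \ref{lemExp}, its average over $j<tT$ converges in $L^1$ to the matrix just computed. The martingale invariance principle \cite[Theorem VIII.3.33]{JS03} now applies. Within one block, \eqref{FCLT} varies by at most $T^{-1/2}$, so the proof is complete.
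\end{proof}

\section{The diffusion constant in dimension two}\label{secPlane}

It remains to prove \eqref{strict}. Let $d=2$ and $\Upsilon(x)=\min(1,\max(0,x))$. It is shown in \cite{MS08} that
\[
\Phi_{\mathbf 0}(\xi,w,z)=\frac6{\pi^2}\,\Upsilon\Big(1+\frac{\xi^{-1}-\max(|w|,|z|)-1}{|w+z|}\Big).
\]
Put $w=-b$ and integrate over $\xi$. For $|b|<z$, the kernel of $\scrK_0$ is found to be
\[
K(z,b)=\frac6{\pi^2}\,\frac1{z-b}\log\frac{1+z}{1+b}=\frac6{\pi^2}\int_1^\infty\frac{dt}{(t+z)(t+b)} .
\]
Its remaining values follow from $K(z,b)=K(b,z)=K(-z,-b)$.

\begin{lem}\label{lemNeg}
For every odd $g\in L^2(-1,1)$,
\[
\int_{-1}^1g\,\scrK_0g\,dz=-\frac{24}{\pi^2}\int_1^\infty\!\int_0^1\frac t{(t-y)^2}\Big(\int_y^1\frac{g(z)}{t+z}\,dz\Big)^2dy\,dt .
\]
\end{lem}

\begin{proof}
For $0<b<z$ we have
\[
\frac1{t+b}-\frac1{t-b}=-\frac1{t+b}\cdot\frac{2b}{t-b},\qquad\frac{2b}{t-b}=\int_0^b\frac{2t}{(t-y)^2}\,dy .
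\]
By symmetry it follows that, for distinct $z,b\in(0,1)$,
\[
K(z,b)-K(z,-b)=-\frac{12}{\pi^2}\int_1^\infty\!\int_0^{\min(z,b)}\frac t{(t-y)^2}\,\frac{dy\,dt}{(t+z)(t+b)} .
\]
Multiply by $2g(z)g(b)$ and integrate over $(0,1)^2$. Fubini's theorem applies, because the integrand above has one sign and $\scrK_0$ is bounded.
\end{proof}

The right hand side in Lemma \ref{lemNeg} is negative unless $g=0$. On odd functions, $\scrK_0$ is thus a negative definite operator of norm less than one. Since $\kappa$ is odd and nonzero, the spectral theorem gives
\[
\int_B\kappa\,\frac{1+\scrK_0}{1-\scrK_0}\,\kappa\,db<\int_B\kappa^2\,db .
\]
This completes the proof of Theorem \ref{thmConst}. \qed

\end{document}
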